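\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}{\Large\bf Lowest weights of twisted modules\\[3pt]
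and covering radii of integral lattices}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every automorphism $g$ of finite order of a strongly rational vertex
operator algebra, some $g$-twisted module is shown to have lowest weight at
most $h_{\min}+\tilde c/16$. For a holomorphic algebra the bound is $c/16$,
and only the lifts of $-1$ to lattice algebras attain it. As an application,
$\Z^n$ is shown to have the largest covering radius among integral
unimodular lattices of rank $n$.
\end{abstract}

\section{Introduction}

Dong, Li and Mason proved in [DLM] that a simple $C_2$-cofinite vertex
operator algebra $V$ has an irreducible $g$-twisted module for every
automorphism $g$ of finite order. Their theorem does not say at what weight
such a module begins. Let $V$ be strongly rational, and let $h_g$ be the least
weight occurring in a $g$-twisted module. This number controls the weights at
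which an orbifold construction can add new vectors to the fixed point
subalgebra. We consider the problem of bounding $h_g$ in terms of the central
charge, whatever the order of $g$.

For lattice algebras this is a problem in the geometry of numbers. Let
$L\subset\R^n$ be an even lattice of rank $n$ with dual $L^\circ$. A rational
vector $\lambda$ gives an automorphism $g=e^{2\pi i\lambda(0)}$ of $V_L$, and
$$h_g=\tfrac12\dist(\lambda,L^\circ)^2 .$$
So the supremum of these numbers is $\frac12\mu(L^\circ)^2$, where $\mu$
denotes the covering radius. Shapira and Weiss [SW], in their approach to
Minkowski's conjecture on products of linear forms, raised the question
whether $\mu\le\sqrt n/2=\mu(\Z^n)$ for all stable lattices. This class
contains the integral unimodular lattices. The reverse Minkowski theory of
Regev and Stephens-Davidowitz [RS], with the slicing theorem [KL], gives
$\mu=O(\sqrt n)$, without the sharp constant. For a unimodular lattice,
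Elkies [E] proved the sharp inequality at one particular point, namely half
of a characteristic vector.

In this paper we solve the problem with the best possible constant. Let $c$
be the central charge of $V$, let $h_{\min}$ be the least weight occurring in
an untwisted module, and let $\tilde c=c-24h_{\min}$ be the effective central
charge. We prove (Theorem \ref{ttwisted}) that
\begin{equation}\label{emain}
h_{\min}\le h_g\le h_{\min}+\frac{\tilde c}{16}.
\end{equation}
No unitarity or positivity is assumed. If $V$ is holomorphic, the upper bound
is $c/16$, and it is attained exactly when $V$ is a lattice algebra and $g$
is a lift of $-1$ (Theorem \ref{tholo}). We deduce (\ref{emain}) from a
statement which involves no group (Theorem \ref{tdefect}). It applies to the
nonlocal $V$-modules defined by any strongly rational conformal subalgebra,
which in physics describe symmetries that need not be invertible.

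For lattices the same argument gives
$$\mu(L^\circ)^2\le \frac n8\quad(L\mbox{ even}),\qquad
\mu(L^\circ)^2\le \frac n4\quad(L\mbox{ integral}),$$
together with all cases of equality (Theorem \ref{teven} and Corollary
\ref{cintegral}). This answers the question of [SW] for integral unimodular
lattices and extends Elkies' theorem to all points of $\R^n$. It says nothing
about general stable lattices. For binary codes, the analogous inequality is a
case of Delsarte's bound [De].

Bounds in the spirit of Hellerman [He] for twisted sectors of unitary conformal
field theories were found by Lin and Shao [LS1-2], for cyclic symmetries of
given order. The analogy between twisted modules and holes of a lattice is
central to the work of M\"oller and Scheithauer [MS] in central charge 24.
When $V$ is holomorphic and $g^2=1$, the bound $c/16$ comes from the valence
formula for $\Gamma_0(2)$. For larger orders the valence formula involves the
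twisted modules of all powers of $g$, and the bound it gives for $h_g$
deteriorates with the order.

We use instead the positivity of the coefficients of a twisted character.
A contour integral produces a vanishing sum of nonnegative terms, each
containing a factor $\sin^2$. This device comes from Viazovska's construction
[V] and from the analytic bootstrap of Caron-Huot [CH] and Maz\'a\v c [Ma].
Hartman, Maz\'a\v c and Rastelli [HMR] related the two and applied them to
eigenfunctions of $\tau\mapsto-1/\tau$. Our functions are not eigenfunctions.
What we use in its place is that their transforms are periodic up to a phase.

Section 2 contains the analytic result. In Section 3 we review the category
of nonlocal modules and construct characters to which that result applies.
Section 4 gives the bounds on lowest weights, and Section 5 treats lattices.

\section{Positive $q$-series and the function $E_c$}

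This section is independent of vertex operator algebras. We bound the first
exponent of a series with positive coefficients in terms of its transform
under $\tau\mapsto-1/\tau$.

Let $\HH$ be the upper half plane. For $\tau\in\HH$ and $x\in\R$ write
$q^x=e^{2\pi ix\tau}$. We use Dedekind's function $\eta$ and the series
$$\theta_2(\tau)=\sum_{n\in\Z}e^{\pi i(n+1/2)^2\tau},\qquad
\theta_4(\tau)=\sum_{n\in\Z}(-1)^ne^{\pi in^2\tau}.$$
Recall that $\theta_4(it)>0$ for $t>0$ and that
\begin{equation}\label{etheta}
\theta_4(\tau+2)=\theta_4(\tau),\quad
\theta_2(\tau+1)^4=-\theta_2(\tau)^4,\quad
\theta_4(-1/\tau)^4=-\tau^2\theta_2(\tau)^4 .
\end{equation}
For $c\in\R$ set
\begin{equation}
E_c(\tau)=q^{c/48}\prod_{n\ge1}(1-q^{n-1/2})^{-c},
\end{equation}
with principal branches. This function has no zeros, and
$|E_c(\tau+2)|=|E_c(\tau)|$. We also have
\begin{equation}\label{eES}
E_c(-1/\tau)=2^{-c/2}q^{-c/24}\prod_{n\ge1}(1+q^n)^{-c}.
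\end{equation}
For $c=1$ this follows from $E_1(\tau)=\eta(\tau)/\eta(\tau/2)$ and
$\eta(-1/\tau)=\sqrt{\tau/i}\,\eta(\tau)$. The general case follows by taking
powers on the imaginary axis, where both sides are positive.

\begin{de}
{\em A {\em positive series} is a nonempty finite or infinite sum
$f(\tau)=\sum_{j\ge0}a_jq^{x_j}$, convergent on $\HH$, with $a_j>0$ and with
real exponents $x_0<x_1<\cdots$. It has {\em type $c$} if
$$f(-1/\tau)=q^{-c/24}\sum_{n\ge0}b_nq^n\qquad(\tau\in\HH)$$
for some complex numbers $b_n$.}
\end{de}

In the next two lemmas, $f$ is a positive series of type $c$ with
$x_0\ge c/48$. Put $y_j=x_j-c/48\ge0$ and $G=f/E_c$. Then for $u\in\HH$,
\begin{equation}\label{eG}
G(u)=P(u)\sum_ja_je^{2\pi iy_ju},\qquad
P(u)=\prod_{n\ge1}\left(1-e^{(2n-1)\pi iu}\right)^c .
\end{equation}
The function $P$ has period 2 and is positive on the imaginary axis. Let
$\kappa=a_0$ if $y_0=0$, and let $\kappa=0$ otherwise.

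\begin{lem}\label{lcusps}
(a) For some $\epsilon>0$, $G(u)=\kappa+O(e^{-\epsilon\im u})$ uniformly for
$\im u\ge1$.

(b) $G(-1/\tau)$ is a holomorphic function of $q$ in the disc $|q|<1$.

(c) $G(2-1/\tau)$ is bounded for $0\le\re\tau\le1$, $\im\tau\ge1$.
\end{lem}

\pf Part (a) follows from (\ref{eG}), and (b) from (\ref{eES}) and the
definition of type. For (c), put $u=2-1/\tau$ and $s=1/\im u$. Then
$s=|\tau|^2/\im\tau$, so that $\im\tau\le s\le\im\tau+1$. Since the $a_j$ are
positive,
$$|f(u)|\le f(i/s)=O(e^{2\pi cs/24})=O(e^{2\pi c\im\tau/24}).$$
On the other hand $|E_c(u)|=|E_c(-1/\tau)|$, and by (\ref{eES}) this is at
least a positive constant times $e^{2\pi c\im\tau/24}$. \eop

\begin{lem}\label{lsum}
The following integral converges absolutely and vanishes:
\begin{equation}\label{esum}
\int_0^\infty\bigl(2G(it)-G(2+it)-G(-2+it)\bigr)\,\theta_4(it)^4\,dt=0 .
\end{equation}
\end{lem}

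\pf Consider the holomorphic form
$$\Omega=(G(u)-\kappa)\,\theta_4(u)^4\,du$$
on $\HH$. For $k=0$ or $2$, the substitution $u=k-1/\tau$ and (\ref{etheta})
give
\begin{equation}\label{epull}
\Omega=-\bigl(G(k-1/\tau)-\kappa\bigr)\,\theta_2(\tau)^4\,d\tau .
\end{equation}
For $k=0$ the right side changes sign under $\tau\mapsto\tau+1$, by Lemma
\ref{lcusps}(b) and (\ref{etheta}). In the variable $u$ this translation is
$\gamma(u)=u/(1-u)$. Thus
\begin{equation}\label{egamma}
\gamma^*\Omega=-\Omega,\qquad \gamma(0)=0,\quad\gamma(1)=\infty,\quad
\gamma(2)=-2 .
\end{equation}

Let $Q$ be the ideal quadrilateral with vertices $\infty,0,1,2$, that is,
$$Q=\{u\in\HH\mid 0\le\re u\le2,\ |u-\tfrac12|\ge\tfrac12,\
|u-\tfrac32|\ge\tfrac12\}.$$
Near each vertex, $Q$ is a vertical half strip in the following coordinate
$\tau$:
$$\begin{array}{c|c|c}
\mbox{vertex}&\mbox{coordinate}&\mbox{strip}\\ \hline
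\infty&u=\tau&0\le\re\tau\le2\\
1&u=\gamma^{-1}(\tau)&-2\le\re\tau\le0\\
0&u=-1/\tau&-1\le\re\tau\le0\\
2&u=2-1/\tau&0\le\re\tau\le1
\end{array}$$
In each case $\Omega=\varphi(\tau)d\tau$, where $\varphi$ decays exponentially
as $\im\tau\to\infty$, uniformly in the strip. In the first two cases this
follows from Lemma \ref{lcusps}(a) and (\ref{egamma}). In the other two it
follows from (\ref{epull}), Lemma \ref{lcusps}(b),(c) and
$\theta_2(\tau)^4=O(e^{-\pi\im\tau})$.

Write $I(a,b)$ for the integral of $\Omega$ along the geodesic from $a$ to
$b$. The integrals along the sides of $Q$ converge absolutely. Cut off the
four corners at $\im\tau=T$, apply Cauchy's theorem, and let $T\to\infty$.
We get
$$I(0,\infty)=I(0,1)+I(1,2)+I(2,\infty).$$
By (\ref{egamma}), $I(0,1)=-I(0,\infty)$ and
$I(1,2)=-I(\infty,-2)=I(-2,\infty)$; in particular the last integral
converges absolutely. Hence
$$2I(0,\infty)-I(2,\infty)-I(-2,\infty)=0 .$$
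Since $\theta_4$ has period 2, the terms containing $\kappa$ cancel, and this
is (\ref{esum}). \eop

\begin{thm}\label{tseries}
Let $f=\sum_ja_jq^{x_j}$ be a positive series of type $c$. Then
$x_0\le c/48$. Equality holds if and only if $f=a_0E_c$.
\end{thm}

\pf It suffices to show that $x_0\ge c/48$ implies that $f$ is a constant
multiple of $E_c$. By (\ref{eG}), the integrand in (\ref{esum}) is
$$4P(it)\,\theta_4(it)^4\sum_ja_j\sin^2(2\pi y_j)\,e^{-2\pi y_jt}.$$
All terms are nonnegative, so Lemma \ref{lsum} forces $y_j\in\frac12\Z$ for
every $j$. Hence $G(u+2)=G(u)$. The function $G(-1/\tau)$ is then invariant
under $\tau\mapsto\tau/(1-2\tau)$ as well as under $\tau\mapsto\tau+1$. These
two transformations generate $\Gamma_0(2)/\{\pm1\}$, whose cusps are $0$ and
$\infty$. By Lemma \ref{lcusps}(a),(b) the function is bounded at both cusps.
It extends to a holomorphic function on a compact Riemann surface, so it is
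constant. \eop

\section{The category $\Rep_UV$ and the element $r$}

Here we recall the facts that we need about tensor categories of modules, and
use them to attach a positive series of type $\tilde c$ to every nonzero
nonlocal module.

A vertex operator algebra $V$ is {\em strongly rational} if it is simple,
self-contragredient, rational and $C_2$-cofinite, with $V_n=0$ for $n<0$ and
$V_0=\C{\bf 1}$. It is {\em holomorphic} if, in addition, $V$ is its only
irreducible module. We write $\Irr V$ for the set of isomorphism classes of
irreducible modules, and $M'$ for the contragredient of $M$. Set
$$Z_M(v,\tau)=\tr_M o(v)q^{L(0)-c/24},\qquad \ch M(\tau)=Z_M({\bf 1},\tau),$$
and let $h(M)$ be the least weight of $M\ne0$.

\begin{prop}\label{precall}
Let $V$ be strongly rational.

(a) {\rm [Z], [DLM]} The set $\Irr V$ is finite, and $c$ and all $h(M)$ are
rational. The $Z_M$, $M\in\Irr V$, converge on $\HH$ and are linearly
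independent functions on $V\times\HH$. There is a matrix $S=S^V$ such that
$$Z_M(v,-1/\tau)=\tau^k\sum_{P\in\Irr V}S_{MP}Z_P(v,\tau)$$
whenever $v$ has weight $k$ for Zhu's operator $L[0]$.

(b) {\rm [H1-2]} The category $\Rep V$ of $V$-modules is a modular tensor
category, in which $\dim M=S_{MV}/S_{VV}$. The matrix $S$ is symmetric,
$(S^2)_{MP}=\delta_{P,M'}$, and $S_{VP}\ne0$. The homomorphisms from the
fusion ring to $\C$ are exactly the maps $M\mapsto S_{MP}/S_{VP}$,
$P\in\Irr V$.
\end{prop}

For the rest of this section, $U\subset V$ are strongly rational vertex
operator algebras with the same conformal vector. As in the introduction,
$$h_{\min}=\min_{M\in\Irr V}h(M),\qquad \tilde c=c-24h_{\min}.$$
Let $[M:X]$ be the multiplicity of $X\in\Irr U$ in $M$. Applying Proposition
\ref{precall}(a) to both algebras, with $v\in U$, and using linear
independence, we obtain
\begin{equation}\label{ebranch}
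\sum_{X\in\Irr U}[M:X]\,S^U_{XY}=\sum_{P\in\Irr V}S^V_{MP}\,[P:Y]
\end{equation}
for $M\in\Irr V$ and $Y\in\Irr U$.

The algebra $V$ is a simple commutative algebra with trivial twist in $\Rep U$
([HKL], [CKM]). A vector of a $V$-module $P$ that is killed by $L(-1)$ is the
image of ${\bf 1}$ under a homomorphism $V\to P$ [L]. So
$[P:U]=\delta_{P,V}$ for $P\in\Irr V$. Taking $M=V$ and $Y=U$ in
(\ref{ebranch}), we see that the dimension of $V$ in $\Rep U$ is
$S^V_{VV}/S^U_{UU}\ne0$. Therefore the following result applies.

\begin{prop}\label{pfusion}{\rm [KO], [HKL], [CKM]}
The category $\Rep_UV$ of modules for the algebra $V$ in $\Rep U$ is a fusion
category, with tensor product $\boxtimes_V$ and unit $V$. Its local objects
form a fusion subcategory, which is $\Rep V$. Induction
$\ind X=V\boxtimes X$ is a tensor functor from $\Rep U$ to $\Rep_UV$, left
adjoint to the restriction functor $\res$.
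\end{prop}

We call the objects of $\Rep_UV$ {\em nonlocal $V$-modules}, allowing local
ones as a special case. Each is a $U$-module of finite length, so it has a
character and, if it is nonzero, a least weight.

Let $K$ and $K_U$ be the complexified Grothendieck rings of $\Rep_UV$ and
$\Rep U$. Extend $\ch$, $\ind$ and $\res$ linearly. Each ring has an
antilinear anti-involution $*$, given by duality. It also has a positive
definite Hermitian form, linear in the first variable, for which the simple
objects are orthonormal. The map $\ind$ is a homomorphism of $*$-algebras, and
\begin{equation}\label{eadj}
\langle ab,e\rangle=\langle b,a^*e\rangle=\langle a,eb^*\rangle,\qquad
\langle\res a,z\rangle=\langle a,\ind z\rangle
\end{equation}
for $a,b,e\in K$ and $z\in K_U$.

Let $d(M)\ge1$ be the Frobenius--Perron dimension of $M\in\Irr V$. The regular
element of $\Rep V$ is
\begin{equation}
r=\sum_{M\in\Irr V}d(M)\,M\in K .
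\end{equation}
It satisfies $r^*=r$ and $r^2=Dr$, where $D=\sum_Md(M)^2$ (see [EGNO],
Chapter 3).

\begin{lem}\label{lmin}
There are $M_*\in\Irr V$ and $s\in\C^\times$ such that
\begin{equation}\label{ereg}
\sum_{M\in\Irr V}d(M)S^V_{MP}=s\,\delta_{P,M_*}\qquad(P\in\Irr V).
\end{equation}
Moreover $h(M_*)=h_{\min}$.
\end{lem}

\pf Since $d$ is a ring homomorphism, $d(M)=S^V_{MM_0}/S^V_{VM_0}$ for some
$M_0$. By Proposition \ref{precall}(b), (\ref{ereg}) holds with $M_*=M_0'$.
Hence for $t>0$ and $M\in\Irr V$,
$$0<\ch M(i/t)\le\ch r(i/t)=s\,\ch M_*(it).$$
As $S^V$ is invertible, every $\ch P(it)$ is a linear combination of the
functions $\ch M(i/t)$. So $\ch P(it)=O(\ch M_*(it))$ as $t\to\infty$, which
means that $h(P)\ge h(M_*)$. \eop

\begin{prop}\label{ptype}
Let $N$ be a nonzero object of $\Rep_UV$. Then
$$\ch(rN)=\sum_{M\in\Irr V}d(M)\ch(M\boxtimes_VN)$$
is a positive series of type $\tilde c$.
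\end{prop}

\pf It is a positive linear combination of finitely many irreducible
characters of $U$, hence a positive series. To find its type, put
$$e_Y=\sum_{X\in\Irr U}\overline{S^U_{XY}}\,X\in K_U\qquad(Y\in\Irr U).$$
By Proposition \ref{precall}(a), for $z\in K_U$ we have
\begin{equation}\label{eS}
\ch z(-1/\tau)=\sum_{Y\in\Irr U}\langle z,e_Y\rangle\ch Y(\tau).
\end{equation}
By Proposition \ref{precall}(b), the map
$z\mapsto\langle z,e_Y\rangle/S^U_{UY}$ is a ring homomorphism. Its kernel is
an ideal of $K_U$, and therefore so is the orthogonal complement $\C e_Y$ of
the kernel. Also, (\ref{ebranch}) and (\ref{ereg}) give
$$\langle\res r,e_Y\rangle=s\,[M_*:Y].$$

Suppose that $[M_*:Y]=0$, and put $p=\ind e_Y$. By (\ref{eadj}),
$$\langle rp,rp\rangle=\langle r^*r,pp^*\rangle
=D\,\langle\res r,e_Ye_Y^*\rangle=0,$$
because $e_Ye_Y^*\in\C e_Y$. Thus $rp=0$, and
$$\langle\res(rN),e_Y\rangle=\langle rN,p\rangle=\langle N,rp\rangle=0 .$$
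So for $z=\res(rN)$, only $U$-submodules $Y$ of $M_*$ contribute to
(\ref{eS}). By Lemma \ref{lmin}, their characters lie in
$q^{h_{\min}-c/24}\C[[q]]=q^{-\tilde c/24}\C[[q]]$. \eop

\section{Lowest weights of nonlocal and twisted modules}

We now combine the two preceding sections, first for an arbitrary subalgebra
$U$ and then for the fixed points of an automorphism.

\begin{thm}\label{tdefect}
Let $U\subset V$ be strongly rational vertex operator algebras with the same
conformal vector. Let $N$ be a nonzero object of $\Rep_UV$, and put
$$\rho(N)=\min_{M\in\Irr V}h(M\boxtimes_VN).$$
Then
$$h_{\min}\le\rho(N)\le h_{\min}+\frac{\tilde c}{16}.$$
The upper bound is attained if and only if $\ch(rN)$ is a constant multiple
of $E_{\tilde c}$. In particular, if $V$ is holomorphic, then $h(N)\le c/16$.
\end{thm}

\pf The first exponent of $\ch(rN)$ is $\rho(N)-c/24$. Proposition
\ref{ptype} and Theorem \ref{tseries} give
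$$\rho(N)\le\frac c{24}+\frac{\tilde c}{48}=h_{\min}+\frac{\tilde c}{16},$$
with the stated condition for equality. If $V$ is holomorphic, then $r=V$ and
$h_{\min}=0$.

For the lower bound, note that each $X\in\Irr U$ is a summand of $\res\ind X$.
By Proposition \ref{ptype}, as $t\to\infty$,
$$0<\ch X(i/t)\le\ch(r\ind X)(i/t)=O(e^{2\pi\tilde ct/24}).$$
Since $S^U$ is invertible, $\ch Y(it)=O(e^{2\pi\tilde ct/24})$ for every
$Y\in\Irr U$. That is, $h(Y)\ge h_{\min}$. \eop

Twisted modules fit into this setting by the following known results.

\begin{prop}\label{porb}
Let $V$ be strongly rational, let $g$ be an automorphism of finite order, and
let $U$ be the subalgebra of fixed points of $g$.

(a) {\rm [DM1], [Mi], [CM]} The algebra $U$ is strongly rational.

(b) {\rm [DLM]} There is at least one irreducible $g$-twisted $V$-module, and
there are only finitely many up to isomorphism.

(c) {\rm [K], [Mc]} Every irreducible $g$-twisted $V$-module $N$ is an object
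of $\Rep_UV$, and $M\boxtimes_VN$ is a $g$-twisted module for every
$M\in\Irr V$.
\end{prop}

Recall that $h_g$ is the minimum of $h(N)$ over the irreducible $g$-twisted
modules $N$.

\begin{thm}\label{ttwisted}
Let $V$ be a strongly rational vertex operator algebra and let $g$ be an
automorphism of finite order. Then
$$h_{\min}\le h_g\le h_{\min}+\frac{\tilde c}{16}.$$
If the upper bound is attained, then $g^2=1$.
\end{thm}

\pf Choose an irreducible $g$-twisted module $N$ with $h(N)=h_g$. By
Proposition \ref{porb}(c) and $V\boxtimes_VN=N$, we have $\rho(N)=h_g$. The
inequalities follow from Theorem \ref{tdefect}.

If the upper bound is attained, then $\ch(rN)$ is a multiple of
$E_{\tilde c}$, so all weights of $N$ lie in $h_g+\frac12\Z$. Let $v\ne0$ be
homogeneous with $gv=e^{2\pi ia}v$. Since $V$ is simple, some mode of $v$ is
nonzero on $N$. With either sign convention for twisted modules, this mode
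changes weights by an element of $\pm a+\Z$. Thus $a\in\frac12\Z$, and
$g^2=1$. \eop

\begin{rem}\label{rsharp}
{\em Let $L$ be a positive definite even lattice of rank $c$. By a {\em lift
of $-1$} we mean an automorphism of finite order of $V_L$ acting as $-1$ on
$\C\otimes L\subset(V_L)_1$. On a module twisted by such an automorphism, the
Heisenberg fields have half-integral modes, so a vector of least weight has
weight $c/16$ [FLM]. Since $h_{\min}=0$ for $V_L$, the upper bound in Theorem
\ref{ttwisted} is attained in every positive integral central charge.}
\end{rem}

To find all cases of equality for holomorphic $V$ we need a standard fact.

\begin{lem}\label{linv}
Let $\sigma$ be an automorphism with $\sigma^2=1$ of a complex reductive Lie
algebra of rank $\ell$. Then $\tr\sigma\ge-\ell$. If equality holds, then
$\sigma$ acts as $-1$ on some Cartan subalgebra.
\end{lem}

\pf Let $\mathfrak k$ and $\mathfrak p$ be the eigenspaces for $1$ and $-1$.
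Let $\mathfrak a\subset\mathfrak p$ be a maximal abelian subspace of
semisimple elements, and let $\mathfrak m$ be its centralizer in
$\mathfrak k$. By [KR],
$\dim\mathfrak k-\dim\mathfrak p=\dim\mathfrak m-\dim\mathfrak a$. So
$\tr\sigma\ge-\dim\mathfrak a$, and $\mathfrak a$ lies in a Cartan
subalgebra. \eop

\begin{thm}\label{tholo}
Let $V$ be holomorphic and let $g$ be an automorphism of finite order. Then
$h_g\le c/16$. Equality holds if and only if there are an even unimodular
lattice $L$ and an isomorphism $V\cong V_L$ under which $g$ is a lift of $-1$.
\end{thm}

\pf By Theorem \ref{ttwisted} and Remark \ref{rsharp}, it remains to describe
$V$ and $g$ when $h_g=c/16$. In that case $g^2=1$. By [DLM] there is a unique
irreducible $g$-twisted module $N$, and $\ch N(-1/\tau)$ is a nonzero constant
multiple of $\tr_Vg\,q^{L(0)-c/24}$. By Theorem \ref{tdefect}, $\ch N$ is a
multiple of $E_c$. Using (\ref{eES}) and comparing constant terms, we get
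$$\tr_Vg\,q^{L(0)}=\prod_{n\ge1}(1+q^n)^{-c}=1-cq+\cdots .$$
So $g$ has trace $-c$ on $V_1$. Dong and Mason [DM2] proved that the Lie
algebra $V_1$ is reductive of rank $\ell\le\tilde c$, and that $V$ is a
lattice algebra if $\ell=\tilde c=c$. By Lemma \ref{linv}, $\ell=c$ and $g$
acts as $-1$ on a Cartan subalgebra of $V_1$. Hence $V\cong V_L$, where $L$ is
unimodular because $V$ is holomorphic. Cartan subalgebras of $V_1$ are
conjugate under inner automorphisms, and these extend to $V$. So we may choose
the isomorphism to carry this Cartan subalgebra to $\C\otimes L$. \eop

\begin{rem}
{\em In the definition of strong rationality, $C_2$-cofiniteness follows from
the other conditions when $V$ is finitely strongly generated [DGRZ] or unitary
[DRXZ]. Our proof uses rationality, and does not decide whether
(\ref{emain}) holds for all simple $C_2$-cofinite algebras.}
\end{rem}

\section{Covering radii of duals of integral lattices}

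For lattices, Poisson summation replaces Section 3, and $\lambda$ need not be
rational. Let $L\subset\R^n$ be a lattice of rank $n$, with dual $L^\circ$ and
Gram determinant $\det L$. The covering radius of $L^\circ$ is
$$\mu(L^\circ)=\max_{\lambda\in\R^n}\dist(\lambda,L^\circ).$$
A {\em root} of $L$ is a vector $\alpha\in L$ with $(\alpha,\alpha)=2$.

\begin{thm}\label{teven}
Let $L$ be an even lattice of rank $n$. Then $\mu(L^\circ)^2\le n/8$. Equality
holds if and only if $L$ contains $n$ pairwise orthogonal roots.
\end{thm}

\pf For $\lambda\in\R^n$ set
$$f(\tau)=\eta(\tau)^{-n}\sum_{\beta\in L^\circ}q^{|\beta+\lambda|^2/2}.$$
This is a positive series with first exponent
$\frac12\dist(\lambda,L^\circ)^2-n/24$. By Poisson summation,
\begin{equation}\label{epoisson}
f(-1/\tau)=(\det L)^{1/2}\,\eta(\tau)^{-n}
\sum_{\alpha\in L}e^{2\pi i(\alpha,\lambda)}q^{|\alpha|^2/2}.
\end{equation}
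Since $L$ is even, $f$ has type $n$. Theorem \ref{tseries} gives
$\dist(\lambda,L^\circ)^2\le n/8$.

If $L$ contains $n$ orthogonal roots, then $L^\circ$ is contained in a copy of
$2^{-1/2}\Z^n$, whose squared covering radius is $n/8$. So equality holds.

Conversely, suppose that $\dist(\lambda,L^\circ)^2=n/8$. Then $f$ is a
multiple of $E_n$. Its exponents are congruent modulo $\frac12\Z$, so
$(\alpha,\lambda)\in\frac12\Z$ for all $\alpha\in L$. From (\ref{eES}) and
(\ref{epoisson}) we get
$$\sum_{\alpha\in L}e^{2\pi i(\alpha,\lambda)}q^{|\alpha|^2/2}
=\prod_{m\ge1}\left(\frac{1-q^m}{1+q^m}\right)^n=1-2nq+\cdots .$$
Let $\mathfrak g$ be the reductive Lie algebra with Cartan subalgebra
$\C\otimes L$ whose roots are the roots of $L$. The inner automorphism
$\sigma=\exp(2\pi i\operatorname{ad}\lambda)$ satisfies $\sigma^2=1$ and has
trace $n-2n=-n$. By Lemma \ref{linv} it acts as $-1$ on a Cartan subalgebra.
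As $\sigma$ is inner, $\mathfrak g$ has trivial center and its Weyl group
contains $-1$. An involution in a Weyl group is a product of reflections in
pairwise orthogonal roots [Ca], and for $-1$ there must be $n$ of them. \eop

\begin{coro}\label{cintegral}
Let $L$ be an integral lattice of rank $n$. Then $\mu(L^\circ)\le\sqrt n/2$,
with equality if and only if $L\cong\Z^n$. In particular, $\Z^n$ is the unique
integral unimodular lattice of rank $n$ with the largest covering radius.
\end{coro}

\pf Apply Theorem \ref{teven} to the even lattice $\sqrt2L$, whose dual is
$L^\circ/\sqrt2$. Equality holds exactly when $L$ contains an orthonormal
basis of $\R^n$. An integral lattice containing $\Z^n$ is equal to $\Z^n$.
\eop

\end{document}
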